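\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\bM}{\bar M}
\newcommand{\hv}{\widehat v}
\newcommand{\rr}{\mathfrak r}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sL}{\mathsf L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
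\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\Pu}{\mathbb P_{\rm u}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Blow-up for the cut-off Boltzmann equation]{On blow-up for the cut-off Boltzmann equation: hard spheres in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite-time blow-up, from smooth data with Gaussian decay, for the cut-off Boltzmann equation on $\T^d$ and $\R^d$, $d\ge3$, for every exponent $\gamma\ge0$ larger than $2\sqrt d/(\sqrt d-1)-d$. For $d\ge4$ this covers all hard potentials, including hard spheres. For $d=3$ the threshold is $\sqrt3$, and we extend the theorem of Jiang, Shao, Wei, Zhang and Zhou to periodic solutions of finite mass and energy, to general integrable angular kernels, to $\gamma>2$, and to data without symmetry. The proof has two parts. A winding argument in the complex plane produces smooth imploding Euler flows for a monatomic gas in every dimension $d\ge4$, with exponents tending to the optimal one. A velocity weight equal to a Maxwellian plus a polynomial tail then reduces the kinetic problem to a contraction.
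\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study singularities of the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=\frac1\eps Q(f,f),\qquad (t,x,v)\in[0,T)\times\Omega\times\R^d,
\end{equation}
where $d\ge3$, $\eps>0$ is the Knudsen number, and $\Omega$ is $\R^d$ or the torus $\T^d=(\R/8\mathbb Z)^d$. The collision operator is
\[
Q(f,f)=\int_{\R^d}\int_{\mathbb S^{d-1}}B\,(f'f_*'-ff_*)\dd\omega\dd v_*,\qquad B=|v-v_*|^\gamma b(\cos\alpha).
\]
Here $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\omega,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\omega,
\]
and $\alpha$ is the angle between $\omega$ and $v-v_*$. On the angular kernel we assume only
\begin{equation}\label{eq:b}
b\ge0,\qquad \int_{\mathbb S^{d-1}}b(\cos\alpha)\dd\omega<\infty,\qquad b\ge b_0>0\ \text{ for $\alpha$ near }\pi/2.
\end{equation}
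Hard potentials are those with $\gamma>0$. Hard spheres in dimension $d$ correspond to $\gamma=1$ and $b=\sin^{3-d}(\alpha/2)$, which satisfies \eqref{eq:b}.

Global solutions are known near Maxwellians \cite{Ukai,GMM} and near vacuum \cite{IllnerShinbrot}. For large data there are the renormalized solutions of DiPerna and Lions \cite{DL}, and there are conditional results on relaxation \cite{DV} and, without cut-off, on regularity \cite{IS}. A conjecture of Villani, recalled in \cite[Section~1]{JSWZZ}, predicts that smooth rapidly decaying data in a periodic box give global smooth solutions for cut-off hard potentials. Zhu \cite{Zhu} recently proved global pointwise bounds for hard spheres when $f$ depends on a single space variable.

A possible source of singularities is the compressible Euler limit \cite{Caflisch}. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} discovered smooth self-similar Euler flows whose density becomes infinite; see also \cite{BCG,CLGSSS}. The monatomic gas, with adiabatic exponent $1+2/d$, is a degenerate case of their analysis. Shao, Wang, Wei and Zhang \cite{SWWZ} treated it for $d=3$, checking one non-degeneracy condition by computer. They remarked that other dimensions should be accessible, subject to a similar condition.

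Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} used the profiles of \cite{SWWZ} to obtain blow-up for the Landau equation with $\sqrt3<\gamma\le2$. The work closest to ours is that of Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ}. They proved blow-up for \eqref{eq:B} with $\Omega=\R^3$, constant $b$ and $\sqrt3<\gamma\le2$, for rotation-invariant solutions of infinite mass. Golding, Henderson and Silvestre \cite{GHS} showed that the known three-dimensional implosions cannot reach $\gamma<\sqrt3$. We are not aware of an earlier singularity from smooth, rapidly decaying data with $\gamma\le\sqrt3$, in any dimension.

To state the result, set
\[
\gamma_d:=\frac{2\sqrt d}{\sqrt d-1}-d,\qquad\text{so that}\qquad \gamma_3=\sqrt3,\quad\gamma_4=0,\quad\gamma_d<0\ \ (d\ge5).
\]
Let $\mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. The isentropic Euler equations for a monatomic gas with density $\theta^d$, velocity $u$ and temperature $\theta^2$ are
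\begin{equation}\label{eq:Euler}
\partial_tu+u\cdot\nabla u+(d+2)\theta\nabla\theta=0,\qquad \partial_t\theta+u\cdot\nabla\theta+\tfrac1d\theta\Div u=0.
\end{equation}
The associated local Maxwellian is $\bM=\mu(\hv)$, where $\hv=(v-u)/\theta$. We call a function \emph{rapidly decreasing} if its product with each power of $\jp v$ is bounded on $[0,t_1]\times\Omega\times\R^d$ for every $t_1<T$.

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $b$ satisfy \eqref{eq:b}, and let $\gamma\ge0$ and $\gamma>\gamma_d$. There exist $r\in(1,2)$ with
\begin{equation}\label{eq:eta}
\eta:=(d+\gamma)(r-1)-r>0,
\end{equation}
constants $T,\eps_0,C>0$, an integer $K$, functions $\Phi_1,\dots,\Phi_J\in C_c^\infty(\Omega\times\R^d)$, and a smooth solution of \eqref{eq:Euler} on $[0,T)\times\Omega$ with $\theta>0$,
\begin{equation}\label{eq:background}
(u,\theta)=(T-t)^{\frac1r-1}(U,\vartheta)\Big(\frac x{(T-t)^{1/r}}\Big)\ \ (|x|\le1),\qquad (u,\theta)=(0,1)\ \ (|x|\ge3),
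\end{equation}
for which the following holds. Let $0<\eps\le\eps_0$, and let $g\in C_c^\infty(\Omega\times\R^d)$ satisfy $\sum_{j\le K}\|\sup_v|\nabla_x^jg|\|_{L^2_x}\le\eps$. Then there is $\mathbf a\in\R^J$ with $|\mathbf a|\le C\eps$ such that \eqref{eq:B} has a positive solution $f\in C^\infty([0,T)\times\Omega\times\R^d)$ with datum
\begin{equation}\label{eq:datum}
f_0=\bM(0)\Big(1+g+\sum_ia_i\Phi_i\Big),\qquad \tfrac12\bM(0)\le f_0\le2\bM(0),
\end{equation}
and with these properties.
\begin{enumerate}
\item $f$ and all its derivatives are rapidly decreasing. On each interval $[0,t_1]\subset[0,T)$, $f$ is the only nonnegative, rapidly decreasing classical solution with datum $f_0$. If $\Omega=\R^d$, then $f-\mu$ decays faster than any power of $|x|+|v|$ on such intervals.
\item $\sup_{t<T}\|f(t)\|_{L^\infty_{x,v}}\le C$.
\item For all $t<T$ and $x\in\Omega$,
\[
\big\|f(t,x,u+\theta\hv)-\mu(\hv)\big\|_{L^1_{\hv}\cap L^2_{\hv}}\le C\eps^{1/2}\min\{1,(T-t)^{1/r}+|x|\}^{\eta/2}.
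\]
In particular, as $t\uparrow T$,
\[
\int f(t,0,v)\dd v=\vartheta(0)^d(T-t)^{-d(r-1)/r}(1+o(1))\longrightarrow\infty .
\]
\item For $0<\delta_x\le1$ and $t$ near $T$, $[f(t)]_{C_x^{\delta_x}L_v^\infty}\gtrsim(T-t)^{-\delta_x/r}$.
\end{enumerate}
\end{theorem}

Multiplying $f$ by a constant changes $\eps$ at will. This gives the following consequence.

\begin{corollary}\label{cor:main}
Consider hard spheres, or any hard potential satisfying \eqref{eq:b}, in dimension $d\ge4$. For every $\eps>0$ there is a smooth positive datum on $\T^d\times\R^d$, with Gaussian decay in $v$ together with all its derivatives, whose solution has unbounded density in finite time. The same is true for $d=3$ and $\gamma>\sqrt3$.
\end{corollary}

Thus the statement conjectured by Villani fails in every dimension $d\ge4$.

\begin{remark}[Dimension three]
For $d=3$, Theorem~\ref{thm:main} removes from \cite[Theorem~1.1]{JSWZZ} the restrictions that $\gamma\le2$, that $b$ is constant and that the solution is symmetric. The function $g$ is arbitrary, so the blow-up is stable with finite codimension. On $\T^3$ the solutions have finite mass, energy and entropy. On $\R^3$ the corresponding relative quantities are finite by (1).
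\end{remark}

\begin{remark}[The range of $\gamma$]\label{rem:range}
Condition \eqref{eq:eta} says that the local Knudsen number tends to zero at the singularity. Every smooth, radial, isentropic self-similar implosion with decaying profile has $r\le r_d:=2\sqrt d/(\sqrt d+1)$; see the lines after \eqref{eq:sys}. Hence \eqref{eq:eta} forces $\gamma>\gamma_d$, and among hard potentials our range is the full range of this mechanism. We do not lower the threshold $\sqrt3$ in dimension three, and three-dimensional hard spheres remain open. We also do not treat the soft potentials $\gamma_d<\gamma<0$ that occur for $d\ge5$.
\end{remark}

\noindent\textbf{Ideas of proof.} As in \cite{BCGJVY,JSWZZ}, we perturb the Maxwellian of an Euler implosion and adjust finitely many parameters in the datum.

\begin{enumerate}[(i)]
\item \emph{The profiles.} The orbit that is regular at the origin must cross the sonic point smoothly and then leave on the correct side of a separatrix. We continue this orbit around the sonic point in the complex plane. Both requirements hold when one complex number $\Delta$ is real and negative. This number is the product of an amplitude and a factor that rotates quickly as $r\uparrow r_d$. The amplitude is a bounded holomorphic function on a half-plane, so the Blaschke condition prevents it from cancelling the rotation. It only remains to see that the amplitude is not identically zero, which we read off from the acoustic limit $r=1$. No computer is used.

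\item \emph{The velocity weight.} The idea of a weight that is Gaussian on a large ball and polynomial outside it is due to \cite{JSWZZ}. We realize it as a sum $m=\bM+\delta p$. In the unknown $\varphi=G/m$, the linearized collision form is linear in $m$, so coercivity follows by adding a Gaussian and a polynomial estimate. We choose $\delta$ so that the tail is almost transported by the free flow. This lets us reach $\gamma<1$.

\item \emph{The energy estimate.} Following \cite{JSWZZ}, we differentiate the macroscopic and microscopic parts separately and recombine them, so that no derivative is lost. We subtract the first Chapman--Enskog correction and linearize at $\bM$ itself. The macroscopic equation is then exactly linear, and the nonlinear problem is a contraction.
\end{enumerate}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:road} states the intermediate results and deduces Theorem~\ref{thm:main}. The profiles are constructed in Section~\ref{sec:profiles}. Sections~\ref{sec:collision} and \ref{sec:euler} treat the collision operator and the linearized Euler equations, and Section~\ref{sec:energy} combines them. Appendix~\ref{app} contains the linear Cauchy theory and the proofs of smoothness, positivity and uniqueness.

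\medskip
\noindent\textbf{Notations and conventions.}
\begin{itemize}
\item $\jp v=(1+|v|^2)^{1/2}$, $p_k=\jp v^{-k}$, $D=\partial_t+v\cdot\nabla_x$, and $\nabla^j$ is the tensor of $x$-derivatives of order $j$ at fixed $v$.
\item We write $\beta=1/r$, $\tau=T-t$ and $y=x/\tau^\beta$.
\item $Q(f,f)$ depends only on the even part of $b$, so we take $b$ even. After rescaling $\eps$ we assume $\int b\dd\omega=1$. We put $\nu[g]=\int|v-v_*|^\gamma g_*\dd v_*$ and $Q^+(g,h)=\iint Bg'_*h'\dd\omega\dd v_*$, and we use the symmetric form $Q(g,h)=Q^+(g,h)-\frac12(g\nu[h]+h\nu[g])$.
\item Outside Appendix~\ref{app}, the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\eps$, $t$ or $x$.
\end{itemize}

\section{A road map of the proof}\label{sec:road}

\subsection{Imploding solutions of the Euler equations}
Let $c_{\rm s}=\sqrt{(d+2)/d}$, $\sC=c_{\rm s}\vartheta$ and $W=\beta y+U$. The pair $\tau^{\beta-1}(U,\vartheta)(y)$ solves \eqref{eq:Euler} if and only if
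\begin{equation}\label{eq:profile}
(1-\beta)U+W\cdot\nabla U+d\,\sC\nabla\sC=0,\qquad(1-\beta)\sC+W\cdot\nabla\sC+\tfrac1d\sC\Div U=0.
\end{equation}
A smooth radial solution of \eqref{eq:profile} on $\R^d$ is called \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(P1)] $\sC\gtrsim\jp y^{1-r}$ and $|\nabla^j(U,\sC)|\lesssim_j\jp y^{1-r-j}$ for all $j\ge0$.
\item[(P2)] For some $y_{\rm s}>0$, the matrix $\nabla W-|\nabla\sC|I$ is positive definite on $|y|\le y_{\rm s}$, and $W\cdot y/|y|>\sC$ on $|y|>y_{\rm s}$.
\end{enumerate}

\begin{theorem}\label{thm:profiles}
For every $d\ge3$, admissible profiles exist for a sequence of exponents $r\uparrow r_d=2\sqrt d/(\sqrt d+1)$.
\end{theorem}

For $d=3$ this is \cite[Theorem~1.1]{SWWZ}, with $U=\mathbf U_E/r$ and $\sC=S_E/(3r)$. That theorem gives (P1) and a uniform positive lower bound for $\nabla W-|\nabla\sC|I$ on $\R^3$. Then $W\cdot y/|y|-\sC$ is strictly increasing in $|y|$ and has one zero, which gives (P2). The case $d\ge4$ is proved in Section~\ref{sec:profiles}.

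Since $r_d/(r_d-1)=\gamma_d+d$, we can fix an admissible profile satisfying \eqref{eq:eta}. We also fix $R>y_{\rm s}$ such that $\nabla W-|\nabla\sC|I$ is positive definite on $|y|\le R$.

We truncate the profile by a backward construction, as in \cite{JSWZZ}. By (P1) and \eqref{eq:Euler}, the derivatives $\partial_t^i\nabla^j$ of the self-similar solution are $O((\tau^\beta+|x|)^{1-r-ir-j})$. Hence it extends smoothly to $t=T$ away from $x=0$, with $\theta>0$. Choose smooth data at $t=T$, with $\theta>0$, that agree with this limit on $1/4\le|x|\le2$ and equal $(0,1)$ on $|x|\ge5/2$. Solve the symmetrizable system \eqref{eq:Euler} backward from these data \cite{Majda}. If $T$ is small, finite speed of propagation shows that the two solutions agree on $1/2\le|x|\le3/2$ and that the new one equals $(0,1)$ on $|x|\ge3$. Gluing them at $|x|=1$ gives \eqref{eq:background}. We fix such a $T$ with $2RT^\beta\le1/2$.

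Define a local length $\ell$ as follows. For $|x|\le1$ let $\ell=\tau^\beta\phi_0(|y|)$, where $\phi_0>0$ is smooth, $\phi_0=1$ on $[0,R]$, and $\phi_0(\varrho)=\varrho$ for $\varrho\ge2R$. For $|x|\ge1$ let $\ell$ be a smooth positive extension that is independent of $t$ and constant on $|x|\ge3$. Set
\[
\rr=\ell^{-r},\qquad\Lambda=\eps^{-1}\theta^{d+\gamma},\qquad\Kn=\eps\ell^\eta,\qquad\sL=\log(1/\Kn).
\]
Thus $\rr$ is the rate of the fluid motion and $\Lambda$ is the collision rate. We have
\begin{equation}\label{eq:scales}
\theta\asymp\ell^{1-r},\qquad\theta/\ell\asymp\rr\asymp\Kn\,\Lambda,\qquad|\partial_t^i\nabla^j(u,\theta)|\lesssim\theta\,\rr^i\ell^{-j}.
\end{equation}

\subsection{Velocity weights and collision estimates}
For a weight $m(v)>0$, write
\[
\jp{g,h}_m=\int\frac{gh}m\dd v,\qquad|g|_m^2=\jp{g,g}_m,\qquad|g|_{m,\pm}=|\jp v^{\pm\gamma/2}g|_m.
\]
A function is \emph{microscopic} if its moments against $1,v,|v|^2$ vanish.

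\begin{proposition}\label{prop:collision}
Let $M=\mu(\cdot-\bar u)$ with $\bar u$ in a bounded set. There is $k_*>d+2\gamma+8$ such that the following hold for $k\ge\tilde k\ge k_*$, with constants independent of $\bar u$, $\delta$ and $\tilde\delta$.
\begin{enumerate}[(a)]
\item $\jp{2Q(M,g),g}_{p_k}\le-c|g|^2_{p_k,+}+C|g|_{p_k}^2$.
\item If $m=M+\delta p_k$ with $\delta\ge0$ small, and $g$ is microscopic, then $\jp{2Q(M,g),g}_m\le-c|g|_{m,+}^2$.
\item If $m=M+\delta p_k$ and $\tilde m=M+\tilde\delta p_{\tilde k}$ with $0\le\tilde\delta\lesssim\delta\le1$, then
\[
|Q(g,h)|_{m,-}\lesssim|g|_{\tilde m}|h|_{m,+}+|h|_{\tilde m}|g|_{m,+}.
\]
\end{enumerate}
\end{proposition}

\subsection{The Euler linearization}
The functions
\[
\psi=\Big(\frac{|\hv|^2}{\sqrt{d(d+2)}},\ \hv,\ \frac{|\hv|^2-d-2}{\sqrt{2(d+2)}}\Big)
\]
form an orthonormal basis of the collision invariants in $L^2(\mu\dd\hv)$. Define
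\[
\Pi G=\int\psi\,G\dd\hv\in\R^{d+2},\qquad\sE z=\bM\,z\cdot\psi,\qquad\cL G=\frac2\eps Q(\bM,G).
\]
Then $\Pi\sE=I$, $\cL\sE=0$ and $\Pi\cL=0$, and the Euler equations say that $\Pi D\bM=0$. The linearized Euler operator is
\begin{equation}\label{eq:T}
\cT z:=\Pi D(\sE z)=\partial_tz+A_i\partial_iz+A_0z,\qquad A_i=u_iI+c_{\rm s}\theta J_i\quad(1\le i\le d).
\end{equation}
Here $J_i(\pi,V,S)=(V_i,\pi e_i,0)$ for $z=(\pi,V,S)$, and $A_0=\Pi D(\bM\psi^{\mathsf T})$ satisfies $|\nabla^jA_0|\lesssim\rr\ell^{-j}$.

For weights $w_j(t,x)>0$ and $z_j=\nabla^jz$, put
\begin{align*}
\cZ_j&=\int w_j\rr|z_j|^2\dd x,\\
\cQ_j&=\int z_j\cdot\Big(\big(\partial_tw_j+\partial_i(w_jA_i)-2w_jA_0\big)z_j+2w_j[\cT,\nabla^j]z\Big)\dd x .
\end{align*}
When $\cT z=0$, the quantity $\cQ_j$ is the time derivative of $\int w_j|z_j|^2\dd x$.

\begin{proposition}\label{prop:euler}
There exist $K\ge2d$, $\sigma\in(3\eta/4,\eta)$, weights $w_0,\dots,w_K$ with
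\[
w_j\asymp\ell^{2j-d-2\sigma},\qquad|\partial_t\log w_j|\lesssim\rr,\qquad|\nabla\log w_j|\lesssim\ell^{-1},
\]
and a finite-rank projection $\Pu$ on $\mathcal H=H^{K-1}(B_R;\R^{d+2})$, with the following properties. Let $s=\log(T/\tau)$ and $Z(s,y)=\tau^{-\beta\sigma}z(t,\tau^\beta y)$.
\begin{enumerate}[(a)]
\item For $0\le j\le K$ we have $\cQ_j\lesssim\sum_{i\le j}\cZ_i$. Moreover,
\[
\cQ_K\le-\cZ_K+C\sum_{i<K}\cZ_i,\qquad\cQ_0\le-\cZ_0+\frac C\tau\|Z\|_{L^2(B_R)}^2 .
\]
\item Let $t_1<T$ correspond to $s=s_1$, and let
\[
\mathcal N=\|\Pu Z(s_1)\|_{\mathcal H}^2+\sum_{j<K}\int_0^{t_1}\!\!\int w_j\rr^{-1}|\nabla^j\cT z|^2\dd x\dd t.
\]
Then, uniformly in $t_1$,
\[
\|\Pu Z(0)\|_{\mathcal H}^2\lesssim\mathcal N,\qquad\int_0^{s_1}\|Z\|_{\mathcal H}^2\dd s\lesssim\|Z(0)\|_{\mathcal H}^2+\mathcal N .
\]
\end{enumerate}
\end{proposition}

\subsection{The weighted spaces}
Let $k_K\ge2k_*+2$ be large, and set
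\begin{equation}\label{eq:mj}
k_j=k_K+\frac{2(K-j)}{r-1},\qquad\delta_j=\eps^2w_j\theta^{-d-k_j},\qquad m_j=\bM+\delta_j\jp{v/\theta}^{-k_j}.
\end{equation}
By \eqref{eq:scales}, $\delta_j\asymp\eps^2\ell^N$ with $N$ independent of $j$. We take $k_K$ so large that $N\ge2\eta$. Then
\begin{equation}\label{eq:mprops}
\Kn^C\lesssim\delta_j\lesssim\Kn^2,\qquad m_i\lesssim m_j\ \ (i\le j),\qquad\jp\hv^n\bM\lesssim_n\sL^{n/2}m_j .
\end{equation}
The last bound is trivial for $\jp\hv^2\le C\sL$. For larger $\hv$, the tail of $m_j$ dominates $\jp\hv^n\bM$.

At each $(t,x)$ we write $\jp{\cdot,\cdot}_j$, $|\cdot|_j$ and $|\cdot|_{j,\pm}$ for the quantities with weight $m_j$, computed in the variable $v/\theta$. In this variable $\eps^{-1}Q$ becomes $\Lambda Q$, and Proposition~\ref{prop:collision} applies with $\bar u=u/\theta$. With sums over $0\le j\le K$ and time integrals over $[0,T)$, define
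\begin{align*}
\|g\|_{\rm in}^2&=\sum_j\int w_j|\nabla^jg|_j^2\dd x\qquad\text{at }t=0,\\
\|G\|_X^2&=\sup_t\sum_j\int w_j|\nabla^jG|_j^2\dd x+\sum_j\iint w_j\rr|\nabla^jG|_{j,+}^2\dd x\dd t,\\
\|F\|_Y^2&=\sum_j\iint w_j\big(\Lambda^{-1}|\nabla^jF|_{j,-}^2+\rr^{-1}|\nabla^j\Pi F|^2\big)\dd x\dd t .
\end{align*}
In the next three statements $\eps$ is small.

\begin{proposition}[The linear problem]\label{prop:linear}
There are $\Phi_1,\dots,\Phi_J\in C_c^\infty(\Omega\times\R^d)$, independent of $\eps$, with the following property. For all $g_0$ and $F$ of finite norm, exactly one pair $(G,\mathbf a)\in X\times\R^J$ solves
\begin{equation}\label{eq:linear}
DG=\cL G+F,\qquad G(0)=g_0+\bM(0)\sum_ia_i\Phi_i .
\end{equation}
It satisfies $\|G\|_X+|\mathbf a|\lesssim\|g_0\|_{\rm in}+\|F\|_Y$.
\end{proposition}

\begin{proposition}[The nonlinear term and the corrector]\label{prop:nonlinear}
For $G,\tilde G\in X$,
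\begin{equation}\label{eq:bilinear}
|G|_K\lesssim\sL^{d/2}\ell^\sigma\|G\|_X,\qquad\|\eps^{-1}Q(G,\tilde G)\|_Y\lesssim\eps^{-3/4}\|G\|_X\|\tilde G\|_X .
\end{equation}
There is a function $G_*$ with $\cL G_*=D\bM$ and $\|G_*\|_X+\|G_*(0)\|_{\rm in}+\|DG_*\|_Y\lesssim\eps$.
\end{proposition}

\begin{proposition}[Regularity]\label{prop:regular}
There is $c_0>0$, independent of $\eps$, with the following property. Let $f$ solve \eqref{eq:B} with a datum of the form \eqref{eq:datum}. If $f-\bM\in X$ and $\sup_{t,x}|f-\bM|_K\le c_0$, then $f$ is smooth and positive, and it satisfies assertions (1) and (2) of Theorem~\ref{thm:main}.
\end{proposition}

\subsection{Proof of the main theorem}
The function $f=\bM+G_*+G$ solves \eqref{eq:B} with datum \eqref{eq:datum} exactly when $(G,\mathbf a)$ solves \eqref{eq:linear} with
\[
g_0=\bM(0)g-G_*(0),\qquad F=\eps^{-1}Q(G_*+G,G_*+G)-DG_* .
\]
Since $m_j\ge\bM$, we have $\|g_0\|_{\rm in}\lesssim\eps$. By Propositions~\ref{prop:linear} and \ref{prop:nonlinear}, the resulting map on $G$ preserves a ball $\|G\|_X\le C\eps$ and has Lipschitz constant $O(\eps^{1/4})$ there. For small $\eps$ it has a fixed point, and $|\mathbf a|\lesssim\eps$. Sobolev embedding gives $\|g\|_{L^\infty}\lesssim\eps$, so $\frac12\bM(0)\le f_0\le2\bM(0)$.

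By \eqref{eq:bilinear} and $\sigma>3\eta/4$,
\[
|f-\bM|_K\lesssim\sL^{d/2}\eps\ell^\sigma\lesssim\Kn^{1/2}.
\]
The norm $|\cdot|_K$ controls $L^1_{\hv}\cap L^2_{\hv}$, so (3) holds. Proposition~\ref{prop:regular} gives smoothness, positivity, (1) and (2).

For (4), choose $y_*$ with $\vartheta(y_*)\ne\vartheta(0)$. By (3), in the variable $\tau^{1-\beta}v$ the functions $f(t,0,\cdot)$ and $f(t,\tau^\beta y_*,\cdot)$ converge in $L^2$ to two different Maxwellians. The supremum of their difference is therefore bounded below as $t\uparrow T$, while the two points are at distance $\tau^\beta|y_*|$. \qed

\section{Construction of the self-similar profiles}\label{sec:profiles}

We prove Theorem~\ref{thm:profiles} for $d\ge4$. The notation introduced in this section is not used elsewhere. The phase portrait is that of \cite{MRRS1,SWWZ}, in different coordinates.

We use the classical theorem of Briot and Bouquet \cite{Hille}. If $\mathcal G$ is holomorphic, $\mathcal G(0,z_0)=0$, and $\mathcal G_z(0,z_0)$ is not a nonnegative integer, then $sz_s=\mathcal G(s,z)$ has exactly one holomorphic solution with $z(0)=z_0$. This solution depends holomorphically on parameters.

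\subsection{Reduction to a scalar equation}
Put $e=(d-1)/d$ and $\delta=2\beta-1$, and define $\lambda$ by
\[
\delta^{-2}=d-(d-1)\lambda .
\]
Then $r\uparrow r_d$ corresponds to $\lambda\downarrow0$. For $\lambda\ge0$ let $\kappa=\sqrt\lambda$. Equations \eqref{eq:profile} read
\[
W\cdot\nabla W-\delta W-\tfrac14(1-\delta^2)y+d\,\sC\nabla\sC=0,\qquad W\cdot\nabla\sC+\tfrac1d\sC\Div W=\delta\sC .
\]
Let a prime denote differentiation in $\log|y|$, and write
\[
W=\frac\delta2(1+q)y,\qquad\sC^2=\frac{\delta^2}4\Sigma|y|^2,\qquad k=(\log\sC)',\qquad\Gamma=e(q^2-\lambda).
\]
The system becomes
\begin{equation}\label{eq:sys}
q'=d\big(1-q-(1+q)k\big),\qquad\Sigma'=2(k-1)\Sigma,\qquad k\big(\Sigma-(1+q)^2\big)=\Gamma .
\end{equation}
A smooth decaying profile has a sonic point, where $\Sigma=(1+q)^2$. There $q^2=\lambda$, so $\lambda\ge0$. This is the bound $r\le r_d$ used in Remark~\ref{rem:range}.

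Define $\zeta$ by $(1+q)k=(1-q)(1+\zeta)$. Then
\begin{equation}\label{eq:recon}
q'=-d(1-q)\zeta,\qquad\Sigma=(1+q)^2+\Gamma/k .
\end{equation}
With $q$ as the independent variable, the equation for $\Sigma$ becomes
\[
d(1-q)\zeta\Big((1+q)k+eq-\frac{\Gamma k_q}{2k}\Big)=(1-k)\big((1+q)^2k+\Gamma\big).
\]
Since $k_q/k=\zeta_q/(1+\zeta)-2/(1-q^2)$, this simplifies to
\begin{equation}\label{eq:zeta}
\frac d2\,\Gamma\,\frac{\zeta\zeta_q}{1+\zeta}=\cA(q,\zeta)+\frac\Gamma{1-q^2}\big((d+1-q)\zeta-2q\big),
\end{equation}
where
\[
\cA(q,\zeta)=(d+1)(1-q)\zeta^2+(d+1-4q)\zeta-2q .
\]
Conversely, a positive solution of \eqref{eq:zeta} gives a solution of \eqref{eq:sys} through \eqref{eq:recon}. The origin corresponds to $q=1$ and the sonic point to $q=\kappa$.

At $q=1$, equation \eqref{eq:zeta} is of Briot--Bouquet type with exponent $-(d+2)/2$. Let $\zeta_{\rm c}$ be its holomorphic solution with $\zeta_{\rm c}(1)=2/d$. By \eqref{eq:recon}, $1-q$ is then an analytic function of $|y|^2$ with a simple zero, and $\Sigma|y|^2$ is analytic and positive. Hence $\zeta_{\rm c}$ defines a profile that is smooth at $y=0$.

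\begin{lemma}\label{lem:barrier}
For $0\le\kappa<1$, the solution $\zeta_{\rm c}$ exists on $(\kappa,1]$ and satisfies
\begin{equation}\label{eq:barrier}
\frac q{d+1}<\zeta_{\rm c}<\frac{2q}{d+1-4q}.
\end{equation}
As $q\downarrow\kappa$, $\zeta_{\rm c}$ tends to the positive root of $\cA(\kappa,\cdot)$ if $\kappa>0$, and $\zeta_{\rm c}/q\to2/(d+1)$ if $\kappa=0$.
\end{lemma}

\begin{proof}
The inequalities hold at $q=1$, and we follow the solution as $q$ decreases. On the lower barrier both terms on the right of \eqref{eq:zeta} are negative. Thus $\zeta_q<0$ there, and no first contact can occur.

Put $n=d+1-4q$. On the upper barrier $\zeta=2q/n$ we have $\cA=(d+1)(1-q)\zeta^2$ and $(d+1-q)\zeta-2q=3q\zeta$. A first contact is excluded if $\zeta_q>(2q/n)_q$, which is equivalent to
\[
\frac{2q(1-q)}\Gamma+\frac{3qn}{(d+1)(1-q^2)}>\frac d{d+1-2q}.
\]
The right side is at most $1/e\le4/3$. If $q<2/3$, the first term exceeds $1/e$ because $\Gamma\le eq^2$. If $q\ge2/3$, then $n/(d+1)\ge1-\frac45q\ge\frac75(1-q)$, so the second term is at least $\frac{21}5\cdot\frac25>\frac43$.

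For the limit, put $z=\zeta/q$. It stays in a compact subset of $(0,\infty)$, and \eqref{eq:zeta} becomes
\begin{equation}\label{eq:z}
\begin{aligned}
\frac{d-1}2(q^2-\lambda)\frac{z(z+qz_q)}{1+qz}&=(d+1)q(1-q)z^2+(d+1-4q)z-2\\
&\quad+\frac{\Gamma}{1-q^2}\big((d+1-q)z-2\big).
\end{aligned}
\end{equation}
The first line on the right is strictly increasing in $z>0$. The terms containing $q^2-\lambda$ but not $z_q$ tend to zero, and $\int\dd q/(q(q^2-\lambda))$ diverges at $q=\kappa$. Hence $z$ converges to the positive zero of the first line at $q=\kappa$.
\end{proof}

\subsection{Continuation around the sonic point}
Call a path in the complex $\Theta$-plane \emph{descending} if $|\arg(-\mathrm d\Theta)|\le\pi/3$ along it.

\begin{lemma}\label{lem:disc}
Let $\cF(\mathsf p,z)$ be holomorphic near a real point $(\mathsf p_0,z_0)$ and real for real arguments. Assume that $\cF(\mathsf p_0,z_0)=0$ and $A:=\cF_z(\mathsf p_0,z_0)>0$. For each small closed disc $\mathbb D$ centred at $z_0$ there is a neighbourhood $\mathcal P$ of $\mathsf p_0$ such that $|\cF_z-A|\le A/10$ on $\mathcal P\times\mathbb D$, and such that the following hold for the equation $z_\Theta=\cF(\mathsf p(\Theta),z)$.
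\begin{enumerate}[(a)]
\item A solution that starts in $\mathbb D$ stays in $\mathbb D$ along every descending path on which $\mathsf p\in\mathcal P$.
\item Let $\Theta_1$ be real and $a>0$. Suppose that $\mathsf p$ is a real holomorphic function of $e^{a\Theta}$ on the disc $|e^{a\Theta}|\le e^{a\Theta_1}$, with values in $\mathcal P$, and that $z(\Theta_1)\in\mathbb D$ is real. Then $z$ is a holomorphic function of $e^{a\Theta}$ near $0$ if and only if $z(\Theta_1+(i-1)\pi/a)$ is real.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\mathbb D$ and then $\mathcal P$ are small, we have $|\cF-A(z-z_0)|\le\frac A5|z-z_0|$ on $\mathcal P\times\partial\mathbb D$. Since $\cos(\pi/3)>1/5$, the flow along a descending path points into $\mathbb D$. This proves (a).

By (a), $z$ is holomorphic and bounded in the sector $|\arg(\Theta_1-\Theta)|\le\pi/4$. The equation is real on the lines $\Im\Theta=0$ and $\Im\Theta=\pi/a$. If $z$ is real at one point of the second line, it is real on both lines within the sector. By Schwarz reflection, $z$ has period $2\pi i/a$ for $\Re\Theta$ very negative. It is then a bounded holomorphic function of $e^{a\Theta}$ in a punctured disc, and the singularity is removable. Conversely, a holomorphic function of $e^{a\Theta}$ that is real for positive arguments is real for negative ones.
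\end{proof}

\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
The set of $\kappa\in(0,1)$ for which $\zeta_{\rm c}$ extends holomorphically to $q=\kappa$ contains no interval.
\end{lemma}

\begin{proof}
Substitute $q=1-(1-\kappa)s$. Equation \eqref{eq:zeta} becomes
\begin{equation}\label{eq:s}
-\frac{d-1}2(1-s)(q+\kappa)\frac{\zeta\zeta_s}{1+\zeta}=\cA(q,\zeta)+\frac{e(1-s)(q+\kappa)}{s(1+q)}\big((d+1-q)\zeta-2q\big).
\end{equation}
This equation also makes sense for $\kappa$ at and near $1$, and the solution $\zeta_{\rm c}$ is analytic in $(s,\kappa)$. Passing to the limit in \eqref{eq:barrier}, we see that for $\kappa=1$ it exists on $[0,1)$ with $1/(d+1)\le\zeta_{\rm c}\le2/(d-3)$. As in Lemma~\ref{lem:barrier}, it tends to the root of $\cA(1,\cdot)$ as $s\uparrow1$.

Let $\mathcal K$ be the set of $\kappa\in(0,1]$ for which $\zeta_{\rm c}$ is holomorphic at $s=1$. Near any $\kappa_0\in(0,1]$, Lemma~\ref{lem:disc} applies with $\Theta=\log(1-s)$ and $\mathsf p=(1-s,\kappa)$. It shows that $\mathcal K$ is locally the zero set of the real-analytic function $\kappa\mapsto\Im\zeta_{\rm c}(\Theta_1+(i-1)\pi)$. If $\mathcal K$ contained an interval, we would therefore have $1\in\mathcal K$.

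For $\kappa=1$, equation \eqref{eq:s} is
\begin{equation}\label{eq:acoustic}
-(d-1)(1-s)\frac{\zeta\zeta_s}{1+\zeta}=(d-3)\zeta-2+e\frac{1-s}s(d\zeta-2).
\end{equation}
Consider $s(\varrho)=\sum_{j\ge1}s_j\varrho^j$ with $(d+2)s_1=d-1$ and $(d+2j)s_j=(2j-1)s_{j-1}$ for $j\ge2$. This series has positive coefficients and radius of convergence one. It solves the linear equation
\[
(1-\varrho)(d\,s+2\varrho s_\varrho)=(d-1)\varrho(1-s),
\]
so $s<1$ on $[0,1)$. Put $\zeta=2\varrho s_\varrho/(d\,s)$. Then $s(1+\zeta)=e(1-s)\varrho/(1-\varrho)$, and taking the logarithmic derivative of this identity in $s$ gives \eqref{eq:acoustic}. Since $\zeta=2/d$ at $s=0$, we have $\zeta=\zeta_{\rm c}$. As $\zeta_{\rm c}$ is bounded, the same identity gives $s\to1$ as $\varrho\uparrow1$.

If $\zeta_{\rm c}$ were holomorphic at $s=1$, the equation $2\varrho s_\varrho=d\,s\,\zeta_{\rm c}(s)$ would continue $s(\varrho)$ holomorphically through $\varrho=1$. This contradicts Pringsheim's theorem on series with positive coefficients.
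\end{proof}

\subsection{The winding argument}
Equation \eqref{eq:z} has the form
\begin{equation}\label{eq:F}
q(q^2-\lambda)z_q=\cF(q,\lambda,z).
\end{equation}
With $z_0=2/(d+1)$, the function $\cF$ is holomorphic near $(0,0,z_0)$, vanishes at this point, and has $A=\cF_z(0,0,z_0)=(d+1)^2/(d-1)>0$. Fix $\mathbb D\subset\{0<\Re z<1\}$ and $\mathcal P$ as in Lemma~\ref{lem:disc}, with $\mathsf p=(q,\lambda)$. We pass to a complex time, as is customary for unfoldings of saddle-nodes and parabolic points (see for instance \cite{RC}):
\[
q^{-2}=\frac{1-e^{2\lambda\Theta}}\lambda .
\]
Then \eqref{eq:F} becomes $z_\Theta=\cF$. For real $\lambda>0$, the negative real axis corresponds to $q>\kappa$, and the line $\Im\Theta=\pi/(2\lambda)$ corresponds to $0<q<\kappa$.

Write $z_{\rm c}=\zeta_{\rm c}/q$. For small $\lambda$ with $\Re\lambda>0$, equation \eqref{eq:F} is of Briot--Bouquet type at $q=0$. Its exponent $-\cF_z/\lambda$ is not a nonnegative integer. Let $z_{\rm s}$ be the holomorphic solution with $z_{\rm s}(0)$ near $z_0$.

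\begin{lemma}\label{lem:winding}
There are arbitrarily small $\lambda>0$ for which the following holds. The solution $z_{\rm s}$ exists on $[0,\kappa)$, the solution $z_{\rm c}$ continues analytically through $q=\kappa$ down to some $q_*\in(0,\kappa)$, both take values in $\mathbb D\cap\R$ there, and $z_{\rm c}(q_*)<z_{\rm s}(q_*)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a bounded holomorphic amplitude.} Fix a large $\Theta_0>0$, and then a small $\lambda_0>0$. Let $\Re\lambda>0$ and $|\lambda|<\lambda_0$. Consider the path that comes from infinity along the ray $\arg\Theta=-\frac12\arg\lambda$ until $|\Theta|=4\Theta_0$, goes straight to $i\Theta_0$, and then goes straight to $-\Theta_0$. We take the branch of $q$ that is close to $(2\Theta_0)^{-1/2}$ at the endpoint.

The path is descending because $\pi/4+\arcsin(1/4)<\pi/3$. On the ray, $|q|^{-2}\ge2\Re(\lambda\Theta)/|\lambda|\ge\sqrt2|\Theta|$. On the two segments, $|\Theta|\ge\Theta_0/2$ and $q^{-2}=-2\Theta(1+O(\lambda_0\Theta_0))$. Thus $(q,\lambda)\in\mathcal P$ along the path, and $q\to0$ at its infinite end. By Lemma~\ref{lem:disc}(a), $z_{\rm s}$ continues along the path and stays in $\mathbb D$. Its value $z_{\rm s}(-\Theta_0)$ is holomorphic in $\lambda$, since the path depends continuously on $\lambda$.

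For $\lambda=0$, Lemma~\ref{lem:barrier} shows that $z_{\rm c}$ lies in the interior of $\mathbb D$ at $q=(2\Theta_0)^{-1/2}$. Hence $z_{\rm c}(-\Theta_0)$ is holomorphic in $\lambda$ and lies in $\mathbb D$ for $|\lambda|<\lambda_0$. We conclude that
\[
H(\lambda):=z_{\rm c}(-\Theta_0)-z_{\rm s}(-\Theta_0)
\]
is bounded and holomorphic on the half-plane $\Re(1/\lambda)>1/\lambda_0$.

\emph{Step 2: the rotating factor.} Let $\lambda>0$ be real. Prolong the path by the segment from $-\Theta_0$ to
\[
\Theta_*=-\Theta_0+(i-1)\frac\pi{2\lambda},
\]
and let $q_*=q(\Theta_*)\in(0,\kappa)$. The prolonged path is the graph of a function of $\Re\Theta$ with slope at most one in absolute value. Deform this function linearly into the constant $\pi/(2\lambda)$. All the intermediate graphs are descending and end at $\Theta_*$. They lie in the part of the strip $0\le\Im\Theta\le\pi/(2\lambda)$ where $|\Theta|\ge\Theta_0/2$, and there $|q|^{-2}\gtrsim\min\{\Theta_0,1/\lambda\}$. By Lemma~\ref{lem:disc}(a) and the monodromy theorem, $z_{\rm s}(\Theta_*)$ is the value at $q_*$ of the real solution $z_{\rm s}$. This real solution stays in $\mathbb D$ on $[0,\kappa)$.

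Continue $z_{\rm c}$ along the last segment as well. The difference of the two solutions satisfies a linear equation, so
\[
\Delta(\lambda):=z_{\rm c}(\Theta_*)-z_{\rm s}(\Theta_*)=H(\lambda)\exp\int_{-\Theta_0}^{\Theta_*}\mathsf b\dd\Theta,\qquad|\mathsf b-A|\le A/10 .
\]
The phase $\phi(\lambda)=\Im\int_{-\Theta_0}^{\Theta_*}\mathsf b\dd\Theta$ is continuous in $\lambda$, and
\begin{equation}\label{eq:phase}
\phi(\lambda)\ge\frac\pi{2\lambda}\Big(1-\frac{\sqrt2}{10}\Big)A\ge\frac A\lambda .
\end{equation}
By Lemma~\ref{lem:disc}(b) with $a=2\lambda$, the solution $z_{\rm c}$ is holomorphic at $q=\kappa$ whenever $\Delta(\lambda)$ is real. Lemma~\ref{lem:nondeg} therefore shows that $H\not\equiv0$. It remains to find arbitrarily small $\lambda$ with $\Delta(\lambda)<0$.

\emph{Step 3: counting.} Put $n=1/\lambda$. The two functions $H(\lambda)\pm\overline{H(\bar\lambda)}$ are bounded and holomorphic on a half-plane in $n$. One of them, call it $h$, is not identically zero. By the Blaschke condition, its large real zeros $n_j$ satisfy $\sum1/n_j<\infty$. The number $N(n)$ of these zeros below $n$ is therefore $o(n)$.

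Suppose that $\Delta\notin(-\infty,0)$ for all large real $n$. On an interval free of zeros of $h$, the values of $H$ stay in an open half-plane bounded by a coordinate axis. The values of $\Delta$ stay in $\mathbb C\setminus(-\infty,0]$. Hence $\phi$ oscillates by at most $3\pi$ on such an interval. It follows that $\phi(1/n)\le C+3\pi N(n)=o(n)$, which contradicts \eqref{eq:phase}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profiles}}
Fix a small $\lambda$ given by Lemma~\ref{lem:winding}. By \eqref{eq:recon}, $z_{\rm c}$ defines an analytic profile from the origin, through the sonic point, to $q=q_*$. For $q_*\le q<\kappa$ we have $\Sigma<(1+q)^2$. In this supersonic region \eqref{eq:sys} is a smooth planar system.

\emph{Leaving the sonic point.} The solution $z_{\rm s}$ gives an invariant graph $\Sigma=\Sigma_{\rm s}(q)$, $0\le q<\kappa$. Along it $q$ decreases to $0$, and $k<1$ for $q>0$ because $(1-q)z_{\rm s}<2$. The graph ends at the equilibrium $P=(0,1-e\lambda)$. The Jacobian determinant at $P$ equals $-4d(1-e\lambda)/(e\lambda)<0$. Thus $P$ is a saddle, and the graph is the branch of its stable manifold that lies in $q>0$.

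Since $\Gamma<0$ and $z_{\rm c}(q_*)<z_{\rm s}(q_*)$, our orbit enters
\[
\mathcal R=\{0<q<\kappa,\ 0<\Sigma<\Sigma_{\rm s}(q)\}.
\]
For fixed $q<\kappa$, the function $k=|\Gamma|/((1+q)^2-\Sigma)$ increases with $\Sigma$. Hence $k<1$ on $\overline{\mathcal R}$ except at $P$ and at the sonic point, where $k$ is not defined. So $\Sigma$ decreases along the orbit, which therefore stays away from the sonic point. The orbit cannot cross the graph or the invariant line $\Sigma=0$. It cannot cross $q=0$, where $q'=d(1-k)>0$.

Suppose it stayed in $\mathcal R$. Then $\Sigma$ would be constant on its limit set, so this set would be $\{P\}$ or a subset of $\{\Sigma=0\}$. The first case is impossible because the orbit is not on the stable manifold. The second is impossible because $q'=(\delta^{-2}-q^2)/(1+q)>0$ on that segment. Hence the orbit reaches $q=\kappa$ with $\Sigma<(1+\kappa)^2$.

\emph{The far field.} On $q=\kappa$ we have $k=0$ and $q'>0$. From then on $q>\kappa$, $k<0$ and $\Sigma'\le-2\Sigma$. The orbit remains supersonic, and
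\[
q'=\frac{\delta^{-2}-q^2}{1+q}+O(\Sigma).
\]
It converges to $(1/\delta,0)$, a sink with eigenvalues $-r$ and $-2r$. Therefore $q-1/\delta=O(|y|^{-r})$ and $\Sigma\asymp|y|^{-2r}$. By \eqref{eq:sys}, the same upper bounds hold for all derivatives in $\log|y|$. Since $U=\frac\delta2(q-1/\delta)y$, we obtain (P1). We also have $W\cdot y/|y|>\sC$ beyond the sonic radius $y_{\rm s}$.

\emph{The interior inequality.} Let $\kappa\le q\le1$, and put $X=1+q-d(1-q)\zeta$ and $Y=(1-q)(1+\zeta)$. In units of $\delta/2$, the eigenvalues of $\nabla W$ are $X$ and $1+q\ge X$, while $|\nabla\sC|=k\sqrt\Sigma$. By \eqref{eq:recon} and \eqref{eq:barrier},
\[
k^2\Sigma=Y^2+\frac{Y\Gamma}{1+q}\le Y^2+eq^2Y,\qquad X-Y=2q-(d+1)(1-q)\zeta\ge\frac{2(d-3)}{d+1}q^2 .
\]
For $d\ge4$ we have $4(d-3)/(d+1)\ge e$. Hence $X>0$ and $X^2>k^2\Sigma$, which completes (P2). \qed

\section{Velocity weights and collision estimates}\label{sec:collision}

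Let $\chi=\cos(\alpha/2)$, so that $|v'_*-v|=\chi|v-v_*|$. Polar coordinates centred at $v$ give the standard change of variables \cite{ADVW}
\begin{equation}\label{eq:CV}
\iint b\,F(v'_*,\alpha)\dd\omega\dd v_*=\int_{\mathbb S^{d-1}}b\,\chi^{-d}\int_{\R^d}F(w,\alpha)\dd w\dd\omega\qquad(F\ge0).
\end{equation}
We order the two velocities by size and set
\[
Q^\sharp(g,h)=\iint B\,\mathbf 1_{|v'_*|\le|v'|}\,g'_*h'\dd\omega\dd v_*,\qquad Q^+(g,h)=Q^\sharp(g,h)+Q^\sharp(h,g).
\]
The next lemma is a version of the classical fact that the gain term is small on rapidly decaying powers; compare \cite{Arkeryd,GMM,GHS}.

\begin{lemma}\label{lem:gain}
Let $k,k'>d+\gamma$ and $c_k=\int b\chi^{k-d-\gamma}\dd\omega$. Uniformly for $0\le g\le p_{k'}$, we have $Q^\sharp(g,p_k)\lesssim\jp v^\gamma p_k$ and
\[
Q^\sharp(g,p_k)\le\Big(c_k\int g+o(1)\Big)\jp v^\gamma p_k\qquad(|v|\to\infty).
\]
\end{lemma}

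\begin{proof}
On the domain of integration, $2|v'|^2\ge|v|^2+|v_*|^2$. Hence $Q^\sharp(1,p_k)\lesssim\jp v^{d+\gamma-k}$. This proves the claim for bounded $v$. It also shows that the region $|v'_*|>|v|/4$ contributes $O(\jp v^{d-k'+\gamma-k})$.

If $w=v'_*$ satisfies $|w|\le|v|/4$, then $|v'|\ge|v-w|/\chi-|w|\ge(|v|-2|w|)/\chi$. By \eqref{eq:CV}, this region contributes at most
\[
c_k\int_{|w|\le|v|/4}g(w)|v-w|^\gamma(|v|-2|w|)^{-k}\dd w .
\]
Dominated convergence finishes the proof.
\end{proof}

Since $c_k\downarrow0$ as $k\to\infty$, we can fix $k_*>d+2\gamma+8$ with $c_{k_*}\le1/100$.

\begin{proof}[Proof of Proposition~\ref{prop:collision}]
Write $p=p_k$, $\nu=\nu[M]\asymp\jp v^\gamma$ and $\|\varphi\|_\rho^2=\int\rho\varphi^2$.

\emph{The polynomial form.} We have $Q^\sharp(p,M)\lesssim Q^\sharp(p,p_{k+1})$ and $\nu/\jp v^\gamma\to1$. Lemma~\ref{lem:gain} therefore gives $Q^+(M,p)\le\frac1{50}\nu p+CM$. Also
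\[
Q^+(M,p\varphi)^2\le Q^+(M,p)\,Q^+(M,p\varphi^2),\qquad\int Q^+(M,p\varphi^2)=\|\varphi\|_{\nu p}^2,
\]
and $|\int\varphi M\nu[p\varphi]|\lesssim\|\varphi\|_M\|\varphi\|_{\nu p}$. Since $2Q(M,p\varphi)=2Q^+(M,p\varphi)-\nu p\varphi-M\nu[p\varphi]$, we get
\begin{equation}\label{eq:polyform}
\int\varphi\,2Q(M,p\varphi)\le-\tfrac12\|\varphi\|_{\nu p}^2+C\|\varphi\|_M^2 .
\end{equation}
This proves (a).

\emph{The Gaussian form.} Let $P$ be the orthogonal projection of $L^2(M\dd v)$ onto the collision invariants, and let
\[
\mathcal E(\varphi):=-\int\varphi\,2Q(M,M\varphi)=\frac14\iiint BMM_*(\varphi'+\varphi'_*-\varphi-\varphi_*)^2 .
\]
Baranger and Mouhot \cite{BM} proved that $\mathcal E(\varphi)\ge c\|\varphi-P\varphi\|_M^2$ whenever the kinetic factor of $B$ is bounded below at infinity and
\[
\inf_{\omega_1,\omega_2}\int\min\{b(\omega_1\cdot\omega),b(\omega_2\cdot\omega)\}\dd\omega>0.
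\]
Both conditions hold here. For the second, use \eqref{eq:b} near a unit vector orthogonal to $\omega_1$ and $\omega_2$.

To gain the weight $\nu$, restrict $\mathcal E$ to $|v_*|\le1$, and bound the square below by $\frac12\varphi^2-3(\varphi_*^2+\varphi'^2+\varphi_*'^2)$. The first term gives $c\|\varphi\|_{\nu M}^2$, and the term $\varphi_*^2$ gives $O(\|\varphi\|_M^2)$. After the pre-post collisional change of variables, each of the other two terms is a multiple of
\[
\int M\varphi^2\iint BM_*\mathbf 1_{|v'_*|\le1}\dd\omega\dd v_*\dd v .
\]
The inner integral is $o(\nu)$ as $|v|\to\infty$, because $b$ is integrable and the set $\{\omega:|v'_*|\le1\}$ has diameter at most $4/|v-v_*|$. Thus $\mathcal E(\varphi)\ge c\|\varphi\|^2_{\nu M}-C\|\varphi\|_M^2$. Applying this to $\varphi-P\varphi$ and using the spectral gap, we find
\begin{equation}\label{eq:gaussform}
\mathcal E(\varphi)\ge c\|\varphi-P\varphi\|_{\nu M}^2 .
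\end{equation}

\emph{Proof of (b).} Put $\varphi=g/m$. Then
\[
\jp{2Q(M,g),g}_m=-\mathcal E(\varphi)+\delta\int\varphi\,2Q(M,p\varphi).
\]
Since $g=M\varphi+\delta p\varphi$ is microscopic, $\|P\varphi\|_{\nu M}\lesssim\delta\|\varphi\|_p$. By \eqref{eq:polyform} and \eqref{eq:gaussform}, the right side is at most
\[
-(c-C\delta)\|\varphi\|_{\nu M}^2-\delta(\tfrac12-C\delta)\|\varphi\|_{\nu p}^2 .
\]
For small $\delta$ this is at most $-c'|g|_{m,+}^2$.

\emph{Proof of (c).} We have $Q^\sharp(M,M)\le\nu M$. By Lemma~\ref{lem:gain}, the other three terms of $Q^\sharp(\tilde m,m)$ are $O(\delta\nu p)$. Hence $Q^\sharp(\tilde m,m)\lesssim\nu m$, and the Cauchy--Schwarz inequality gives
\[
|Q^\sharp(g,h)|_{m,-}^2\lesssim\int Q^\sharp\Big(\frac{g^2}{\tilde m},\frac{h^2}m\Big)=\iint_{|v_*|\le|v|}|v-v_*|^\gamma\frac{g_*^2}{\tilde m_*}\frac{h^2}m\lesssim|g|_{\tilde m}^2|h|_{m,+}^2 .
\]
For the loss terms we use $|\nu[g]|\lesssim\jp v^\gamma|g|_{\tilde m}$.
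\end{proof}

\section{The Euler linearization}\label{sec:euler}

We prove Proposition~\ref{prop:euler}. The spatial weights follow the approach of \cite{CCSV,BCGJVY}: condition (P2) is used inside the sonic sphere, and a decreasing weight is used outside it.

\subsection{The spatial weights}
For a scalar function $h$, let $\mathfrak Dh=\partial_th+u\cdot\nabla h+c_{\rm s}\theta|\nabla h|$. This expression is subadditive in $h$. By \eqref{eq:T}, $\partial_th+A_i\partial_ih\le(\mathfrak Dh)I$ as symmetric matrices. We call $\{|y|\le R\}$ the \emph{core}.

Choose a smooth nonincreasing function $g_1$ that is constant on $[0,y_{\rm s}]$ and equals $\varrho^{-r}$ for $\varrho\ge R$. Define the bounded smooth function
\[
\mathfrak g=g_1(|y|)-C_2t\quad(|x|\le1),\qquad\mathfrak g=\tau\ell^{-r}-C_2t\quad(|x|\ge1).
\]
For $|x|\le1$ we have $\mathfrak Dg_1(|y|)=\tau^{-1}(W\cdot y/|y|-\sC)g_1'$. By (P1) and (P2), this is nonpositive, and it is at most $-c\rr$ when $|y|\ge R$. Taking $C_2$ large, we obtain
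\[
\mathfrak D\mathfrak g\le0\ \text{ everywhere},\qquad\mathfrak D\mathfrak g\le-c\rr\ \text{ outside the core}.
\]

Let $\lambda_{\min}$ be the least eigenvalue of the symmetric part of $\nabla u$. Consider $\mathfrak D\log\ell-\lambda_{\min}+c_{\rm s}|\nabla\theta|$. It is $O(\rr)$ everywhere. In the core it equals $-\tau^{-1}$ times the least eigenvalue of $\nabla W-|\nabla\sC|I$. Hence $\phi=\ell e^{N_1\mathfrak g}$, with $N_1$ large, satisfies
\begin{equation}\label{eq:phi}
\mathfrak D\log\phi-\lambda_{\min}+c_{\rm s}|\nabla\theta|\le-c_1\rr\qquad\text{on }[0,T)\times\Omega .
\end{equation}
For $\sigma\in[0,\eta]$ set $w_j=\phi^{2j}\ell^{-d-2\sigma}e^{N_2\mathfrak g}$. We have $\cQ_0\le\int w_0(\mathfrak D\log w_0+C\rr)|z|^2$. If $N_2$ is large, the bracket is at most $-\rr$ outside the core. This gives the bound on $\cQ_0$ in (a).

For $j\ge1$, the part of $2z_j\cdot[\cT,\nabla^j]z$ that is quadratic in $z_j$ is a sum, over the components $(\pi,V,S)=\tilde z$ of $z_{j-1}$, of
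\[
-2j\Big(\partial_au_i\,\partial_a\tilde z\cdot\partial_i\tilde z+c_{\rm s}\partial_a\theta\,(\partial_a\pi\,\partial_iV_i+\partial_aV_i\,\partial_i\pi)\Big).
\]
The first term in the bracket is at least $\lambda_{\min}|\nabla\tilde z|^2$. In the second we use
\[
\partial_a\pi\,\partial_iV_i=\partial_i\pi\,\partial_aV_i+\partial_a(\pi\partial_iV_i)-\partial_i(\pi\partial_aV_i)
\]
and integrate the last two terms by parts, which produces lower-order terms only. What remains is $2c_{\rm s}\partial_a\theta\,\partial_aV_i\,\partial_i\pi$, of size at most $c_{\rm s}|\nabla\theta||\nabla\tilde z|^2$. With \eqref{eq:phi} we obtain
\begin{equation}\label{eq:Qj}
\cQ_j\le-(2c_1j-C_1)\cZ_j+C_j\cZ_j^{1/2}\sum_{i<j}\cZ_i^{1/2},
\end{equation}
where $c_1$ and $C_1$ do not depend on $j$ or $\sigma$. Choose $K\ge2d$ with $2c_1(K-1)\ge C_1+2$. This proves (a).

\subsection{The unstable modes}
In the core, $\tau\cT$ has coefficients independent of $s$ when written in the variables $(s,y)$. All characteristics leave through $|y|=R$, because $W\cdot y/|y|>\sC$ there. Given $Z_0\in\mathcal H$, extend it to a function supported in $B_{2R}$ by a fixed extension operator, rescale, solve $\cT z=0$, and set $S(s)Z_0=z(t,\tau^\beta\cdot)|_{B_R}$. The result does not depend on the extension, and $S$ is a strongly continuous semigroup on $\mathcal H$.

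Apply \eqref{eq:Qj} with $j=K-1$ and $\sigma=\eta$. The lower-order terms are controlled by the usual $H^{K-2}$ estimate, so
\[
\|S(s)Z_0\|_{\mathcal H}\le Ce^{-\beta\eta s}\|Z_0\|_{\mathcal H}+C(s)\|Z_0\|_{H^{K-2}(B_R)},
\]
with $C$ independent of $s$. The embedding of $\mathcal H$ in $H^{K-2}(B_R)$ is compact. By Hennion's theorem \cite{Hennion}, such an inequality for $s=1,2,\dots$ implies that the essential spectral radius of $S(1)$ is at most $e^{-\beta\eta}$. We can therefore choose $\sigma\in(3\eta/4,\eta)$ so that $S(1)$ has no spectrum on the circle of radius $e^{-\beta\sigma}$.

Let $\Pu$ be the Riesz projection for the spectrum outside this circle. It has finite rank and commutes with $S(s)$. The semigroup $\tilde S(s)=e^{\beta\sigma s}S(s)$ decays exponentially on $\ker\Pu$ as $s\to\infty$, and on $\operatorname{ran}\Pu$ as $s\to-\infty$. We have
\[
Z(s)=\tilde S(s)Z(0)+\int_0^s\tilde S(s-s')N(s')\dd s',\qquad N=\tau^{1-\beta\sigma}(\cT z)(t,\tau^\beta y),
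\]
and $\int_0^{s_1}\|N\|_{\mathcal H}^2\dd s\lesssim\mathcal N$ by scaling. Integrate $(I-\Pu)Z$ forward from $0$, and integrate $\Pu Z$ backward from $s_1$. Young's convolution inequality gives (b). \qed

\section{The weighted energy estimates}\label{sec:energy}

\subsection{The differentiated equations}
Let $G$ solve $DG=\cL G+F$ on $[0,t_1]$, in the class provided by Lemma~\ref{lem:cauchy}. Write $G=\sE z+H$ with $z=\Pi G$, and put
\[
H_j=\nabla^jH,\qquad G_j=\sE z_j+H_j .
\]
Being microscopic is a condition independent of $(t,x)$, so $\Pi H_j=0$ and $\Pi\partial_tH_j=0$. Applying $\Pi$ to the equation gives
\begin{equation}\label{eq:macro}
\cT z=\Pi F-\Pi(v\cdot\nabla H).
\end{equation}
We have $|G_j|_j\asymp|z_j|+|H_j|_j$. Moreover $\sum_{j}\ell^j|G_j|_j\asymp\sum_j\ell^j|\nabla^jG|_j$, and the same holds for the norms $|\cdot|_{j,+}$. Set $\mathsf h_{-1}=0$ and
\[
\mathsf z_j=\sum_{i\le j}\ell^{i-j}|z_i|,\qquad\mathsf h_j=\sum_{i\le j}\ell^{i-j}|H_i|_{i,+},\qquad\mathsf f_j=\sum_{i\le j}\ell^{i-j}|\nabla^iF|_{i,-}.
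\]

Since $D$ commutes with $\nabla^j$ and $\cL G=\cL H$,
\[
R_j:=(D-\cL)G_j=[\nabla^j,\cL]H+\nabla^jF-D\big([\nabla^j,\sE]z\big).
\]
We estimate the first term by Proposition~\ref{prop:collision}(c), using $|\nabla^i\bM|_{j,+}\lesssim\ell^{-i}$ and \eqref{eq:mprops}. The commutator $[\nabla^j,\sE]z$ is $\bM$ times a polynomial in $\hv$, and it contains at most $j-1$ derivatives of $z$. We remove its time derivative with \eqref{eq:macro}. This gives
\begin{equation}\label{eq:Rj}
|R_j|_{j,-}\lesssim\Lambda\ell^{-1}\mathsf h_{j-1}+\rr(\mathsf z_j+\mathsf h_j)+\mathsf f_j .
\end{equation}
The macroscopic part of $R_j$ can be computed precisely. By the definition of $R_j$, and by $\nabla^j$ applied to \eqref{eq:macro},
\begin{equation}\label{eq:PiRj}
\Pi R_j=\cT z_j+\Pi(v\cdot\nabla H_j)=[\cT,\nabla^j]z+\nabla^j\Pi F+O(\rr\mathsf h_j).
\end{equation}

\subsection{The energy inequality}
Define
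\[
E_j=\int w_j|G_j|_j^2\dd x,\qquad\cD_j=\int w_j\Lambda|H_j|_{j,+}^2\dd x,
\]
and let $\cF(t)$ be the time integrand in $\|F\|_Y^2$.

\begin{lemma}\label{lem:energy}
For small $\eps$ and $0\le j\le K$,
\[
E_j'+c\cD_j\le\cQ_j+C\sum_{i<j}\cD_i+C\eps^{1/4}\sum_{i\le j}(\cZ_i+\cD_i)+C\cF+C(\cF\cZ_j)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mj}, we have $E_j=\iint|G_j|^2\mathfrak m_j^{-1}\dd v\dd x$ with
\[
\mathfrak m_j=\theta^dw_j^{-1}m_j=\theta^dw_j^{-1}\bM+\eps^2(\theta^2+|v|^2)^{-k_j/2}.
\]
Therefore
\begin{equation}\label{eq:Eprime}
E_j'=\int w_j\Big(2\jp{\cL H_j+R_j,G_j}_j-\jp{G_jD\log\mathfrak m_j,G_j}_j\Big)\dd x .
\end{equation}

\emph{The collision and source terms.} We have $\sE z_j/m_j=(z_j\cdot\psi)\big(1-(m_j-\bM)/m_j\big)$. The Cauchy--Schwarz inequality and $\delta_j^{1/2}\lesssim\Kn$ give, for any function $h$,
\[
\jp{h,\sE z_j}_j=z_j\cdot\Pi h+O(\Kn\,|z_j|\,|h|_{j,-}).
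\]
Combining this with Proposition~\ref{prop:collision} and $\Pi\cL=0$, we get
\begin{align*}
\jp{\cL H_j,G_j}_j&\le-c\Lambda|H_j|_{j,+}^2+C\rr|z_j||H_j|_{j,+},\\
\jp{R_j,G_j}_j&\le z_j\cdot\Pi R_j+C\big(|H_j|_{j,+}+\Kn|z_j|\big)|R_j|_{j,-}.
\end{align*}

\emph{The transport term.} The second summand of $\mathfrak m_j$ has logarithmic derivative $O\big(\theta|D\theta|/(\theta^2+|v|^2)\big)=O(\rr)$, with no growth in $v$. Hence
\[
-D\log\mathfrak m_j=\frac\bM{m_j}\mathsf q_j+\frac{m_j-\bM}{m_j}O(\rr),\qquad\mathsf q_j:=D\log\frac{w_j}{\theta^d\bM}=O(\rr\jp\hv^3).
\]
By \eqref{eq:mprops}, $|D\log\mathfrak m_j|\lesssim\sL^{3/2}\rr$. So the part of the transport term that contains $H_j$ is $O(\sL^{3/2}\rr\,\mathsf h_j(\mathsf z_j+\mathsf h_j))$.

For the purely macroscopic part we use $0\le\bM-\bM^3/m_j^2\le2(m_j-\bM)$ and $k_j>d+7$. This part equals
\[
\int(z_j\cdot\psi)^2\mathsf q_j\bM\dd\hv+O(\delta_j\rr|z_j|^2).
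\]
Apply $D$ to $w_j(\theta^d\bM)^{-1}(\bM\psi)(\bM\psi)^{\mathsf T}$ and integrate in $v$. This gives
\[
w_j\int\psi\psi^{\mathsf T}\mathsf q_j\bM\dd\hv=\partial_tw_j+\partial_i(w_jA_i)-w_j(A_0+A_0^{\mathsf T}).
\]
Together with the commutator in \eqref{eq:PiRj}, this term contributes exactly $\cQ_j$ to \eqref{eq:Eprime}.

\emph{The errors.} Insert \eqref{eq:Rj} and \eqref{eq:PiRj}. Since $\sL^{3/2}\Kn^{1/2}\lesssim\eps^{1/4}$,
\[
\sL^{3/2}\rr\,\mathsf h_j(\mathsf z_j+\mathsf h_j)+\Kn\,\rr\,\mathsf z_j^2\lesssim\eps^{1/4}(\rr\mathsf z_j^2+\Lambda\mathsf h_j^2).
\]
The remaining terms are
\[
\Lambda\ell^{-1}\mathsf h_{j-1}|H_j|_{j,+},\qquad\mathsf f_j\big(|H_j|_{j,+}+\Kn|z_j|\big),\qquad|z_j||\nabla^j\Pi F|.
\]
Young's inequality handles the first two, and the Cauchy--Schwarz inequality handles the third.
\end{proof}

We now add these inequalities with positive coefficients. Give the order $K$ the coefficient one. Choose the coefficients of the orders $K-1,\dots,1$ successively large, so that each $\cD_i$ with $i\ge1$ is absorbed. By Proposition~\ref{prop:euler}(a), the terms $\cQ_j$ contribute at most $-\cZ_K+C\sum_{i<K}\cZ_i$.

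Integration by parts gives $\cZ_i\lesssim\cZ_{i-1}^{1/2}(\cZ_i+\cZ_{i+1})^{1/2}$ for $0<i<K$. Hence $\cZ_i\le\varsigma\cZ_K+C_\varsigma\cZ_0$ for every $\varsigma>0$. We are left with $C(\cZ_0+\cD_0)$, which we absorb by a large multiple of the inequality of order zero. Finally we take $\eps$ small and integrate in time. If $X(t_1)$ denotes the norm restricted to $[0,t_1]$, the result is
\begin{equation}\label{eq:closed}
\|G\|_{X(t_1)}^2+\sum_j\int_0^{t_1}\cD_j\dd t\lesssim\|G(0)\|_{\rm in}^2+\|F\|_Y^2+\int_0^{s_1}\|Z\|_{L^2(B_R)}^2\dd s .
\end{equation}

\subsection{Selection of the initial data}
\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By density, there are $Z_1,\dots,Z_J\in C_c^\infty(B_{2R})$ such that the vectors $\Pu(Z_i|_{B_R})$ form a basis of $\operatorname{ran}\Pu$. Choose $\tilde\psi\in C_c^\infty(\R^d;\R^{d+2})$ with $\int\psi\tilde\psi^{\mathsf T}\mu\dd\hv=I$. Set $\Phi_i=Z_i(x/T^\beta)\cdot\tilde\psi(\hv)$ at $t=0$, so that $\Pi(\bM(0)\Phi_i)=Z_i(x/T^\beta)$.

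For each $\mathbf a$, Lemma~\ref{lem:cauchy} solves \eqref{eq:linear} uniquely on every interval $[0,t_1]$. We have
\[
|\mathbf a|\lesssim\|\Pu Z(0)\|_{\mathcal H}+\|g_0\|_{\rm in},\qquad\|Z(0)\|_{\mathcal H}+\|G(0)\|_{\rm in}\lesssim|\mathbf a|+\|g_0\|_{\rm in}.
\]
For $j<K$ we have $|\nabla^j\Pi(v\cdot\nabla H)|\lesssim\rr\ell\,\mathsf h_{j+1}$. By \eqref{eq:macro} and $\rr\lesssim\eps\Lambda$,
\[
\mathcal N\lesssim\|\Pu Z(s_1)\|_{\mathcal H}^2+\|F\|_Y^2+\eps\sum_j\int_0^{t_1}\cD_j\dd t .
\]
Combine these bounds with Proposition~\ref{prop:euler}(b) and \eqref{eq:closed}. For small $\eps$ the dissipation is absorbed, and we obtain, uniformly in $t_1$,
\begin{equation}\label{eq:apriori}
|\mathbf a|+\|G\|_{X(t_1)}\lesssim\|g_0\|_{\rm in}+\|F\|_Y+\|\Pu Z(s_1)\|_{\mathcal H}.
\end{equation}

The map $\mathbf a\mapsto\Pu Z(s_1)$ is affine between spaces of dimension $J$. Its linear part is injective by \eqref{eq:apriori}. Hence there is $\mathbf a(t_1)$ for which $\Pu Z(s_1)=0$. These vectors are bounded, and any limit point as $t_1\uparrow T$ gives a solution with the stated estimate.

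For uniqueness, note that $G\in X$ implies $\int_0^\infty\|Z\|_{\mathcal H}^2\dd s<\infty$. Thus $\Pu Z(s_1)\to0$ along a sequence, and \eqref{eq:apriori} applies to the difference of two solutions.
\end{proof}

\subsection{The nonlinear term and the corrector}
\begin{proof}[Proof of Proposition~\ref{prop:nonlinear}]
By \eqref{eq:mprops}, $|\nabla\log m_j|\lesssim\sL/\ell$. All our weights are therefore comparable, uniformly in $v$, on the ball $B_x$ of radius $c\ell/\sL$ centred at $x$. For $i+d\le j\le K$, the Sobolev inequality on this ball gives
\begin{equation}\label{eq:sobolev}
\ell^{2i}|\nabla^iG(x)|_j^2\lesssim\sL^d\ell^{2\sigma}\sum_{l\le j}\int_{B_x}w_l|\nabla^lG|_l^2\dd x',
\end{equation}
and the same holds for the norms $|\cdot|_{j,+}$. This proves the first bound in \eqref{eq:bilinear}. Since $\sigma>3\eta/4$, we also have
\begin{equation}\label{eq:gainKn}
\sL^d\ell^{2\sigma}\Lambda\lesssim\eps^{-3/2}\sL^d\Kn^{1/2}\rr\lesssim\eps^{-3/2}\rr .
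\end{equation}

We have $\Pi Q=0$. By Proposition~\ref{prop:collision}(c) with $m=m_j$ and $\tilde m=m_K$, and by symmetry in $G$ and $\tilde G$, it suffices to bound
\[
\iint w_j\Lambda\,|\nabla^iG|_K^2\,|\nabla^{j-i}\tilde G|_{j,+}^2\dd x\dd t,\qquad0\le i\le j\le K.
\]
If $i\le K-d$, apply \eqref{eq:sobolev} to the first factor. Otherwise $i>d$, so $(j-i)+d\le j$, and we apply \eqref{eq:sobolev} to the second factor. In both cases \eqref{eq:gainKn} bounds the integral by $C\eps^{-3/2}\|G\|_X^2\|\tilde G\|_X^2$.

We turn to $G_*$. Use Proposition~\ref{prop:collision}(b) and (c) with $\delta=0$. By the Lax--Milgram lemma, $\cL$ is an isomorphism from the microscopic functions with $|\cdot|_{\bM,+}<\infty$ onto those with $|\cdot|_{\bM,-}<\infty$. Its inverse has norm $O(\Lambda^{-1})$. As $D\bM$ is microscopic, we may set $G_*=\cL^{-1}D\bM$. It vanishes for $|x|\ge3$.

Near a fixed point $(t_0,x_0)$, both $\bM$ and $D\bM$ are smooth functions of $(t,x)$ with values in the Gaussian spaces attached to $(t_0,x_0)$. So the equation $\cL G=D\bM$ has a solution that is smooth with values in these fixed spaces. This solution equals $G_*$, by the injectivity given by Proposition~\ref{prop:collision}(b) with $\delta>0$. The derivatives of $G_*$ are microscopic. Differentiating $\cL G_*=D\bM$ and using \eqref{eq:scales}, we find by induction that
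\[
|\partial_t^i\nabla^jG_*|_{\bM,+}\lesssim\Kn\,\rr^i\ell^{-j}.
\]
By \eqref{eq:mprops}, $|\jp\hv h|_j\lesssim\sL^{1/2}|h|_{\bM}$. Hence
\[
|\nabla^jDG_*|_{j,-}\lesssim\sL^{1/2}\Kn\,\rr\,\ell^{-j},\qquad|\nabla^j\Pi DG_*|\lesssim\Kn\,\rr\,\ell^{-j}.
\]
The squares of the three norms in the statement are therefore bounded by a constant times
\[
\eps^2\sup_t\int_{|x|\le3}\ell^{-d+2(\eta-\sigma)}\dd x+\eps^2\int_0^T\!\!\int_{|x|\le3}\ell^{-d-r+2(\eta-\sigma)}\dd x\dd t .
\]
Both integrals are finite because $\sigma<\eta$.
\end{proof}

\appendix
\section{Linear theory, regularity and positivity}\label{app}

Fix $\eps$ and $t_1<T$. Constants may now depend on both, unless we say otherwise. On $[0,t_1]$ we have $1/\mathfrak m_j\asymp\jp v^{k_j}$.

\subsection{The linear Cauchy problem}
Let $n_0\ge\dots\ge n_K\ge k_*$. Denote by $\mathbb X_\pm$ the space of functions with $\jp v^{(n_j\pm\gamma)/2}\nabla^jG\in L^2_{t,x,v}$ for all $j\le K$. Let $\mathbb X_0$ be the space of data with $\jp v^{n_j/2}\nabla^jG\in L^2_{x,v}$, and let $\mathbb E=\{G\in\mathbb X_+:DG\in\mathbb X_-\}$. Integration along characteristics shows that $\mathbb E\subset C([0,t_1];\mathbb X_0)$. It also shows that $D|\nabla^jG|^2=2\nabla^jG\cdot D\nabla^jG$ on $\mathbb E$, which justifies our energy identities.

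\begin{lemma}\label{lem:cauchy}
The map
\[
G\longmapsto\big(DG-2\eps^{-1}Q(\bM+\tilde G,G),\ G(0)\big)
\]
is an isomorphism from $\mathbb E$ onto $\mathbb X_-\times\mathbb X_0$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\tilde G=0$ and $n_j=k_j$.
\item All $n_j$ equal $k_K$, $\tilde G\in\mathbb E$, and $\sup_{t,x}|\tilde G|_K\le c_0$, where $c_0$ is small and independent of $\eps$ and $t_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Test the equation for $\nabla^jG$ against $(\theta^2+|v|^2)^{n_j/2}\nabla^jG$. This weight has bounded logarithmic derivative along $D$. We use Proposition~\ref{prop:collision}(a), and (c) with $\delta=\tilde\delta=1$. In the corresponding polynomial norms, the terms with all derivatives on $G$ are at most
\[
\Lambda\Big(-(c-Cc_0)|\nabla^jG|_+^2+C(1+|\tilde G|_+^2)|\nabla^jG|^2\Big),
\]
where $c$ and $C$ do not depend on $\eps$ or $t_1$. By Sobolev embedding, $\sup_x|\tilde G|_+^2$ is integrable in time.

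The other terms have the form $Q(\nabla^i(\bM+\tilde G),\nabla^{j-i}G)$ with $i\ge1$. We place $\nabla^i\bM$ in $L^\infty_x$, and likewise $\nabla^i\tilde G$ if $i\le K-d$. If $i>K-d$, we place $\nabla^{j-i}G$ in $L^\infty_x$. In every case only the norms of $G$ of order less than $j$ occur. Gr\"onwall's inequality and induction on $j$ bound $\|G\|_{\mathbb E}$ by the norm of its image.

The same estimate holds uniformly when $2\eps^{-1}Q(\bM+\tilde G,G)$ is replaced by its convex combinations with $-\jp v^\gamma G$. The operator $D+\jp v^\gamma$ is inverted explicitly, so the method of continuity applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:regular}}
We take $c_0$ so small that $\nu[|f-\bM|]\le\frac12\nu[\bM]$ and $\int|f|\dd v\le2\int f\dd v$. We write $\nu_f=\eps^{-1}\nu[f]\gtrsim\jp v^\gamma$.

\emph{Smoothness in $(x,v)$.} We use a parameter argument in the style of Angenent \cite{Angenent}. For $h=(h_1,h_2)\in\R^{2d}$, let $f^h(t,x,v)=f(t,x+h_1+th_2,v+h_2)$. By Galilean invariance $f^h$ solves \eqref{eq:B}. So $G^h=f^h-\bM^h$ solves
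\[
DG^h=\eps^{-1}Q(2\bM^h+G^h,G^h)-D\bM^h,\qquad G^h(0)=(f_0-\bM(0))^h .
\]
Take all $n_j=k_K$. This is a smooth equation for $(h,G^h)\in\R^{2d}\times\mathbb E$, because $f_0-\bM(0)\in C_c^\infty$. Its derivative in $G^h$ at $h=0$ is the isomorphism of Lemma~\ref{lem:cauchy}(ii). The map $h\mapsto G^h\in\mathbb E$ is continuous, so it is smooth by the implicit function theorem. By Sobolev embedding, all $(x,v)$-derivatives of $f$ are continuous and $O(\jp v^{-k_K/2})$. In particular they are $O(p_{k_*+1})$.

\emph{A comparison principle.} Let $\mathsf p(x,v)>0$ satisfy $|v\cdot\nabla\log\mathsf p|\le C$. Let $g\ge0$, and assume that $N(t)=\sup_{[0,t]\times\Omega\times\R^d}g/\mathsf p$ is finite. Then
\begin{equation}\label{eq:MP}
Dg+\nu_fg\le N(t)\big(\tfrac12\nu_f+C\big)\mathsf p\quad\Longrightarrow\quad N(t_1)\le C'N(0).
\end{equation}
Indeed, integration along characteristics gives $N(t)\le N(0)+\frac12N(t)+C\int_0^tN$. In the three applications below, the hypothesis follows from Lemma~\ref{lem:gain} and the uniform limit $\nu[f]/\jp v^\gamma\to\int f\dd v$ as $|v|\to\infty$. Bounded velocities are covered by the constant $C$.

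\emph{Positivity.} The negative part of $f$ satisfies $Df_-+\nu_ff_-\le2\eps^{-1}Q^+(f_+,f_-)$. Take $\mathsf p=p_{k_*}$. Since $f_+\lesssim p_{k_*+1}$, we have
\[
Q^+(f_+,\mathsf p)\le\Big(c_{k_*}\int f_++o(1)\Big)\jp v^\gamma\mathsf p.
\]
So \eqref{eq:MP} gives $f_-=0$. Then $Df\ge-\nu_ff$ gives $f>0$.

\emph{Decay in $v$.} Take $g=f$ and $\mathsf p=p_n+\varsigma p_{k_*}$, with $n\ge k_*$ and $0<\varsigma\le1$. We have $Q^+(f,f)=2Q^\sharp(f,f)\le2NQ^\sharp(f,\mathsf p)$ and $c_n\le c_{k_*}$. Hence \eqref{eq:MP} applies with constants independent of $\varsigma$. Letting $\varsigma\to0$ shows that $f$ is rapidly decreasing. By interpolation, so are its $(x,v)$-derivatives. Equation \eqref{eq:B} then gives the same for all time derivatives.

\emph{Uniqueness and decay in $x$.} Let $\tilde f$ be a nonnegative, rapidly decreasing classical solution. Put $g=|f-\tilde f|$ and $h=f+\tilde f$. Then
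\[
Dg+\nu_fg\le\eps^{-1}\big(Q^+(h,g)+h\,\nu[g]\big).
\]
For $n\ge0$, take $\mathsf p=p_k\big((1+|x|^2+|v|^2)^{-n/2}+\varsigma\big)$, with $n=0$ on the torus. In $Q^\sharp$ we have $|v'|\ge|v|/\sqrt2$, so
\[
Q^\sharp(h,\mathsf p)\le2^{n/2}\Big(c_k\int h+o(1)\Big)\jp v^\gamma\mathsf p .
\]
The rapid decay of $h$ gives $Q^\sharp(\mathsf p,h)+h\nu[\mathsf p]\lesssim(\jp x^{-n}+\varsigma)p_{k+n}\lesssim\mathsf p$. For $k$ large, \eqref{eq:MP} applies uniformly in $\varsigma$. With $n=0$ this proves uniqueness. With $\tilde f=\mu$ and $n$ arbitrary, it proves the decay of $f-\mu$ on $\R^d$. This completes (1).

\emph{The uniform bound.} In this step the constants do not depend on $\eps$ or $t_1$. Let $N$ be the supremum of $f$ for $t\le t_1$. Since $b$ is even, $Q^+(f,f)$ is twice its part with $\alpha\le\pi/2$. For $\alpha\le\alpha_0$ we use $f'f'_*\le Nf'_*$. For $\alpha_0<\alpha\le\pi/2$ we use $f'f'_*\le f'+N|f-\bM|'_*$, which holds because $\bM\le1$. Formula \eqref{eq:CV} and its analogue for $v'$ give
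\[
Q^+(f,f)\le CN\nu[f]\int_{\alpha\le\alpha_0}b\dd\omega+C_{\alpha_0}\nu[f]+CN\nu[|f-\bM|].
\]
We have $\nu[|f-\bM|]\lesssim c_0\nu[f]$. For small $\alpha_0$ and $c_0$ it follows that $Df\le\nu_f(N/2+C-f)$. Hence $N\le\max\{\|f_0\|_{L^\infty},N/2+C\}$, which proves (2). \qed

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, \emph{Entropy dissipation and long-range interactions}, Arch. Ration. Mech. Anal. 152 (2000), 327--355.

\bibitem{Angenent} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{Arkeryd} L. Arkeryd, \emph{$L^\infty$ estimates for the space-homogeneous Boltzmann equation}, J. Stat. Phys. 31 (1983), 347--361.

\bibitem{BM} C. Baranger and C. Mouhot, \emph{Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials}, Rev. Mat. Iberoam. 21 (2005), 819--841.

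\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi 13 (2025).

\bibitem{Caflisch} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{CLGSSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, \emph{Non-radial implosion for compressible Euler and Navier--Stokes in $\T^3$ and $\R^3$}, arXiv:2310.05325.

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller and V. Vicol, \emph{Vorticity blowup in 2D compressible Euler equations}, arXiv:2407.06455.

\bibitem{DV} L. Desvillettes and C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005), 245--316.

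\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{Hennion} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993), 627--634.

\bibitem{Hille} E. Hille, \emph{Ordinary differential equations in the complex domain}, Wiley, 1976.

\bibitem{IllnerShinbrot} R. Illner and M. Shinbrot, \emph{The Boltzmann equation: global existence for a rare gas in an infinite vacuum}, Comm. Math. Phys. 95 (1984), 217--226.

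\bibitem{IS} C. Imbert and L. Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022), 625--703.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

\bibitem{Majda} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{MRRS1} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid I: smooth self-similar inviscid profiles}, Ann. of Math. 196 (2022), 567--778.

\bibitem{MRRS2} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid II: singularity formation}, Ann. of Math. 196 (2022), 779--889.

\bibitem{RC} C. Rousseau and C. Christopher, \emph{Modulus of analytic classification for the generic unfolding of a codimension 1 resonant diffeomorphism or resonant saddle}, Ann. Inst. Fourier 57 (2007), 301--360.

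\bibitem{SWWZ} F. Shao, S. Wang, D. Wei and Z. Zhang, \emph{Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases}, arXiv:2501.15701.

\bibitem{Ukai} S. Ukai, \emph{On the existence of global solutions of mixed problem for non-linear Boltzmann equation}, Proc. Japan Acad. 50 (1974), 179--184.

\bibitem{Zhu} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, arXiv:2612.02164.

\end{thebibliography}

\end{document}
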